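\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S^n}
\newcommand{\Om}{\varOmega}
\newcommand{\W}{\mathcal W}
\newcommand{\f}{\varphi}
\newcommand{\spd}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The top Alexandrov--Fenchel inequality]{The top Alexandrov--Fenchel inequality without star-shapedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Alexandrov--Fenchel inequality between the integrals of the $(n-1)$-th and the $(n-2)$-th mean curvature for all $(n-1)$-convex domains in $\R^{n+1}$, $n\le7$, of any shape and topology. If the higher curvature is replaced by its absolute value, no convexity is needed at all. In arbitrary dimension we obtain the inequality for strictly $(n-1)$-convex domains with at most one handle. Equality holds only for balls.
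\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Om\subset\R^{n+1}$, $n\ge2$, be a bounded open set with smooth boundary $M$, let $E_k$ be the normalized $k$-th mean curvature of $M$, and put $V_k=|\Ss|^{-1}\int_ME_k$. Convex domains satisfy the Alexandrov--Fenchel inequalities
\begin{equation}\label{AF}
V_{k-1}^{\frac1{n-k+1}}\le V_k^{\frac1{n-k}},\qquad 1\le k\le n-1.
\end{equation}
Their extension to non-convex domains is the main geometric application of the inverse curvature flows
\begin{equation}\label{flow}
\dot x=F^{-p}\nu .
\end{equation}
For concave $F$, these flows make admissible star-shaped hypersurfaces round if $p=1$, by the work of Gerhardt \cite{G90} and Urbas \cite{Ur}. Gerhardt \cite{G14} extended this to $0<p<1$, and to $p>1$ for strictly convex hypersurfaces when $F$ vanishes on the boundary of the positive cone. Using $p=1$ and $F=E_k/E_{k-1}$, Guan and Li \cite{GL} proved \eqref{AF} for star-shaped domains which are \emph{$k$-convex}, i.e., which satisfy $E_1,\dots,E_k\ge0$.

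The flow needs a restriction on the shape of $\Om$, since it cannot carry a hypersurface with a handle into a sphere. The basic question is whether the inequality needs one. It is conjectured that \eqref{AF} holds for every $k$-convex domain. The statement goes back to Trudinger \cite{Tr}, whose argument is incomplete, see \cite{GL}.

For $k=1$ the inequality is known for outward minimizing domains, by an argument of Huisken based on the weak flow of \cite{HI}, see also \cite{AFM}. Chang and Wang \cite{CW} obtained inequalities with non-sharp constants for $(k+1)$-convex domains, and other special shapes are treated in \cite{Li,SW}. The case $n=2$ has very recently been settled in \cite{LL2,FM,MW}. For $n\ge3$ the closest result is due to J.~Li and X.~Li \cite{LL1}, who proved the case $k=n-1$ when $M$ is diffeomorphic to $\Ss$. This is a true restriction: a thin tube around any embedded closed curve is strictly $(n-1)$-convex. To our knowledge the conjecture has not been proved for any pair $(n,k)$ with $n\ge3$.

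We prove it for the pairs $(n,n-1)$, $n\le7$, and obtain partial results in all dimensions.

\begin{thm}\label{T1}
Let $2\le n\le7$ and let $\Om\subset\R^{n+1}$ be a bounded open set with smooth boundary $M$. Then
\begin{equation}\label{main}
|\Ss|\int_ME_{n-2}\le\Big(\int_M|E_{n-1}|\Big)^2,
\end{equation}
with equality if and only if $\Om$ is a ball. In particular, \eqref{AF} with $k=n-1$ holds for every $(n-1)$-convex domain.
\end{thm}

For instance, the scalar curvature and the mean curvature $H=3E_1$ of any closed connected embedded hypersurface in $\R^4$ satisfy
\begin{equation}
\Big(\int_M|\mathrm{Scal}|\Big)^2\ge24\pi^2\int_MH .
\end{equation}

\begin{thm}\label{T2}
Let $n\ge2$ be arbitrary and let $\Om$ be connected. Then \eqref{main} is valid, with equality only for balls, under either of the following assumptions:
\begin{enumerate}
\item[(i)] the circumradius of $\Om$ is at most the mean width of its convex hull;
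\item[(ii)] $\Om$ is strictly $(n-1)$-convex and its Euler characteristic satisfies $\chi(\Om)\ge0$.
\end{enumerate}
\end{thm}

A strictly $(n-1)$-convex domain has the homotopy type of a graph, so (ii) means that there is at most one handle.

Our framework is the one Li and Li \cite{LL2} introduced for surfaces. The component function of Section~\ref{S3}, its supersolution property for $n=2$, and the splitting of the curvature measure by an obstacle problem are theirs, and the signed support function of Section~\ref{S6} is taken from \cite{LL1}. Their argument ends with the fact that in $\R^3$ the circumradius never exceeds the mean width, which is false for every $n\ge3$. The main new step is a replacement for this fact: the circumradius is bounded by the mean value of a comparison function together with its deficit in Minkowski's quadratic inequality, and this deficit can be absorbed. We also give a short proof of the supersolution property in all dimensions, based on spanning trees, and a duality argument which handles one handle in any dimension.

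We do not prove the whole conjecture. The cases $k\le n-2$, among them mean convex domains for $n\ge3$, are not treated here, and for $k=n-1$, $n\ge8$, we obtain only Theorem~\ref{T2}.

\section{Definitions and conventions}

Unless stated otherwise, $\Om$ is connected; its boundary $M$ need not be. Let $\nu$ be the outward normal and $\kappa_i$ the eigenvalues of $d\nu$. The function $\binom nkE_k$ is the $k$-th elementary symmetric polynomial of the $\kappa_i$. We call $\Om$ strictly $k$-convex if $E_1,\dots,E_k>0$. The area measures of $M$ and $\Ss$, both divided by $|\Ss|$, are denoted by $d\mu$ and $d\xi$. Integrals without a domain are taken over $\Ss$, with respect to $d\xi$ if no measure is shown. We put
\begin{equation}
A=\int_ME_{n-2}\,d\mu,\qquad I=\int_M|E_{n-1}|\,d\mu,
\end{equation}
so that \eqref{main} reads $A\le I^2$. Each component of $M$ contains a point at which all $\kappa_i$ are non-zero, namely a point farthest from the origin. In particular $I>0$.

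Let $h(\xi)=\max_{x\in\bar\Om}\spd x\xi$ be the support function. The mean width of the convex hull is $2\int h$, and $R$ denotes the circumradius. Define a measure $m$ of total mass $I$ on $\Ss$ by
\begin{equation}
\int\f\,dm=\int_M\{\f(\nu)E_{n-1}^++\f(-\nu)E_{n-1}^-\}\,d\mu,
\end{equation}
where $E^\pm=\max(\pm E,0)$. The Hsiung--Minkowski formula \cite{Hs} gives
\begin{equation}\label{mink}
A=\int_ME_{n-1}\spd x\nu\,d\mu\le\int h\,dm .
\end{equation}

On $\Ss$ we use the self-adjoint operator
\begin{equation}
L=\tfrac1n\Delta+1 .
\end{equation}
If $u$ is positively homogeneous of degree one on $\R^{n+1}$, then
\begin{equation}\label{hom}
\Delta_{\R^{n+1}}u=n|\xi|^{-1}(Lu)(\xi/|\xi|)
\end{equation}
in the sense of distributions away from the origin. Hence $Lh\ge0$, because $h$ is convex.

Let $v_l$ be the component of $v$ in the spherical harmonics of degree $l$. On this space $L$ acts as $-(l-1)(l+n)/n$. With $\|\cdot\|$ the norm of $L^2(d\xi)$, define
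\begin{equation}
\delta(v)=\sum_{l\ge2}\frac{(l-1)(l+n)}n\|v_l\|^2,\qquad
\|v\|_*^2=\sum_{l\ge2}\frac n{(l-1)(l+n)}\|v_l\|^2 .
\end{equation}
For smooth $v$ we then have
\begin{equation}\label{spec}
\int Lv=\int v,\qquad \int vLv=\Big(\int v\Big)^2-\delta(v),
\end{equation}
and, if $\Phi\in L^2$ has no component of degree one,
\begin{equation}\label{CS}
\int\Phi v\le\int\Phi\int v+\|\Phi\|_*\sqrt{\delta(v)} .
\end{equation}

Let $T_j$ be the convolution on $\Ss$ with a smooth non-negative kernel of integral one, which depends only on the distance and vanishes at distances larger than $1/j$. It commutes with $L$ and preserves inequalities and integrals.

We call $\Om$ \emph{algebraic} if $\Om=\{x\in B:P(x)<0\}$, where $B$ is an open ball and $P$ is a polynomial, positive on $\partial B$, whose gradient does not vanish on $M$. Approximating a defining function by polynomials, we find for every $\Om$ algebraic domains $\Om_j$, diffeomorphic to $\Om$, whose boundaries converge to $M$ in $C^2$. The corresponding $h_j$ and $m_j$ satisfy
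\begin{equation}\label{approx}
T_jh_j\to h\quad\text{uniformly},\qquad (T_jm_j)\,d\xi\to m\quad\text{weakly}.
\end{equation}
For the basic facts on semialgebraic sets (dimension, cell decomposition, uniform finiteness in families) we refer to \cite{BCR}.

\section{The component function}\label{S3}

Let $f$ be a Morse function on a closed connected Riemannian manifold $N$, and let $\beta(t)$ be the number of components of $\{f\ge t\}$. Define
\begin{equation}\label{defW}
\W(f)=\max f+\int_{-\infty}^{\max f}(\beta(t)-1)\,dt\ \ge\ \max f .
\end{equation}
A critical point is a \emph{peak} if the Hessian has no positive eigenvalue, and a \emph{pass} if it has exactly one.

\begin{lem}\label{morse}
\textup{(i)} There is a connected graph $G$, whose vertices are the peaks and whose edges are the passes, such that
\begin{equation}\label{tree}
\W(f)=\sum_{p\ \mathrm{peak}}f(p)-\max_{\mathcal T}\sum_{q\in\mathcal T}f(q),
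\end{equation}
where $\mathcal T$ runs through the spanning trees of $G$.

\textup{(ii)} Let $g$ be smooth and constant near each critical point of $f$, and assume $|\nabla g|\le\frac12|\nabla f|$. Then the functions $f\pm g$ are Morse functions with the same peaks as $f$, and
\begin{equation}
\W(f+g)+\W(f-g)\le2\W(f).
\end{equation}

\textup{(iii)} If $f$ and $\tilde f$ are Morse functions with at most $Z$ peaks each, then
\begin{equation}\label{stab}
|\W(f)-\W(\tilde f)|\le4Z\sup|f-\tilde f| .
\end{equation}
\end{lem}

\begin{proof}
(i) By \cite{Sm}, the gradient $Y$ of $f$ is a Morse--Smale field after an arbitrarily small change of the metric. The two trajectories ascending from a pass then end at peaks, and this defines $G$. For regular $t$, the set $\{f\ge t\}$ has the homotopy type of a cell complex whose $1$-skeleton is the subgraph $G_t$ of all peaks and passes with values at least $t$.

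Thus $\beta(t)$ is the number of vertices of $G_t$ minus the number of edges of a spanning forest of $G_t$. A spanning tree of $G$ has at most the latter number of edges in $G_t$. It has exactly that number, for all $t$, if its edges are selected greedily in the order of decreasing values. Integrating in $t$, and noting that a tree has one edge fewer than it has vertices, we obtain \eqref{tree}.

(ii) Choose the change of the metric so small that $|dg(Y)|<df(Y)$ away from the critical points. Then $Y$ is also gradient-like for $f\pm g$, and the critical points and their Hessians are unchanged. Hence \eqref{tree} holds for all three functions with the same graph, and its right-hand side is concave in $f$.

(iii) The integral in \eqref{defW} is the total length of the finite intervals in the persistence diagram of degree zero of the superlevel sets, and there are at most $Z-1$ of them. Let $\varepsilon=\sup|f-\tilde f|$. By the stability theorem \cite{CEH}, the intervals of $f$ and $\tilde f$ can be partially matched in such a way that matched endpoints differ by at most $\varepsilon$ and unmatched intervals have length at most $2\varepsilon$. This implies \eqref{stab}.
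\end{proof}

For the rest of this section $\Om$ is algebraic. To avoid Morse theory with boundary we pass to the closed connected manifold
\begin{equation}
N=\{(x,y)\in\bar\Om\times\R^2:P(x)+|y|^2=0\}
\end{equation}
and the functions $f_\xi(x,y)=\spd x\xi$, $0\ne\xi\in\R^{n+1}$. The critical points of $f_\xi$ are the points $(x,0)$ with $x\in M$ and $\nu(x)=\pm\xi/|\xi|$. The Hessian at such a point is
\begin{equation}
-\spd\xi\nu\,\mathrm{diag}\big(\kappa_1,\dots,\kappa_n,2|\nabla P|^{-1},2|\nabla P|^{-1}\big).
\end{equation}
Therefore peaks and passes both satisfy $\nu=\xi/|\xi|$. At a peak all $\kappa_i$ are positive, and at a pass exactly one is negative.

Call $\xi$ \emph{regular} if $f_\xi$ is a Morse function. The regular vectors form an open semialgebraic cone of full measure, on which the number of critical points is bounded by a constant $Z$. In view of \eqref{stab} and \eqref{defW}, the \emph{component function}
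\begin{equation}
W(\xi)=\W(f_\xi)
\end{equation}
extends to a Lipschitz function on $\R^{n+1}$, homogeneous of degree one, with $W\ge h$.

The function $W$ is semialgebraic. Indeed, by \eqref{tree} its graph over the regular vectors is contained in a semialgebraic set with finite fibres, namely the set of all signed sums of critical values. On each cell of an adapted cylindrical decomposition, the continuous function $W$ must agree with one of the sections of this set.

\begin{lem}\label{kink}
Suppose that $\xi_0\neq0$ and that $f_{\xi_0}$ has only finitely many critical points. Then, for every unit vector $e$,
\begin{equation}\label{jump}
\limsup_{s\downarrow0}\frac{W(\xi_0+se)+W(\xi_0-se)-2W(\xi_0)}s\le0 .
\end{equation}
\end{lem}

\begin{proof}
Given $\varepsilon>0$, choose a smooth $g$ on $N$ with $|g-f_e|\le\varepsilon$ which is constant in a neighbourhood of each critical point of $f_{\xi_0}$. Outside smaller neighbourhoods, $|\nabla f_\xi|$ has a positive lower bound for all $\xi$ near $\xi_0$. Hence there is $s_0>0$ such that Lemma~\ref{morse}(ii) applies to $f_\xi$ and $sg$ for all regular $\xi$ near $\xi_0$ and all $0<s<s_0$. If $\xi\pm se$ are regular too, \eqref{stab} lets us replace $f_\xi\pm sg$ by $f_{\xi\pm se}$, and we get
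\begin{equation}
W(\xi+se)+W(\xi-se)-2W(\xi)\le8Z\varepsilon s .
\end{equation}
For fixed $s$ these $\xi$ are dense near $\xi_0$, so the inequality also holds at $\xi_0$. Since $\varepsilon$ was arbitrary, \eqref{jump} follows.
\end{proof}

\begin{thm}\label{super}
If $\Om$ is algebraic, then $LW\le m$ on $\Ss$ in the sense of distributions.
\end{thm}

\begin{proof}
We first show that the singular part of $\Delta_{\R^{n+1}}W$ is non-positive. The function $E_n$ is analytic and does not vanish identically on any component of $M$, so $\{E_n=0\}$ has dimension at most $n-1$. An infinite fibre of $\nu$ meets this set in dimension at least one. Hence the directions with an infinite fibre form a semialgebraic subset of $\Ss$ of dimension at most $n-2$. It follows that, for a given unit vector $e$, the assumption of Lemma~\ref{kink} holds at every point of almost every line parallel to $e$.

The restriction $w$ of $W$ to such a line is Lipschitz and semialgebraic. It is of class $C^2$ outside a finite set, and $w'$ is monotone on each of finitely many intervals, whose number is bounded independently of the line. Thus $w'$ has uniformly bounded variation, and its distributional derivative consists of the pointwise derivative and finitely many jumps. By \eqref{jump} the jumps are non-positive. Moreover, $W$ is of class $C^2$ on an open set of full measure. By Fubini's theorem the pointwise derivative $W_{ee}$ is locally integrable and bounds the distributional one from above. Summing over an orthonormal basis, we obtain the same statement for the Laplacian.

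It remains to estimate the pointwise Laplacian. Near a regular vector, the solutions of $\nu(x)=\xi/|\xi|$ form finitely many smooth branches $x_i(\xi)$. The functions $u_i=\spd{x_i(\xi)}\xi$ satisfy $Du_i=x_i$, so the eigenvalues of $D^2u_i$ are $0$ and the numbers $(|\xi|\kappa_j)^{-1}$. Hence
\begin{equation}
\Delta_{\R^{n+1}}u_i=\frac n{|\xi|}\,\frac{E_{n-1}}{E_n}(x_i).
\end{equation}
By \eqref{tree}, $W$ agrees at each point with one of finitely many sums in which the peaks have the sign $+$ and some of the passes have the sign $-$. Almost everywhere on the set where $W$ agrees with one such sum, the second derivatives agree as well. Since $E_n>0$ at peaks and $E_n<0$ at passes, every term contributes $n|\xi|^{-1}E_{n-1}/|E_n|$. In view of \eqref{hom} we conclude
\begin{equation}
LW\le\rho,\qquad\rho(\xi)=\sum_{\nu(x)=\xi}\frac{E_{n-1}^+}{|E_n|}(x),
\end{equation}
in the sense of distributions. Finally, for $\f\ge0$ the area formula gives
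\begin{equation*}
\int\f\rho=\int_{\{E_n\ne0\}}\f(\nu)E_{n-1}^+\,d\mu\le\int\f\,dm .\qedhere
\end{equation*}
\end{proof}

\section{First estimates}

Now let $\Om$ be an arbitrary connected domain with smooth boundary, and let $\Om_j$ be as in \eqref{approx}. We write
\begin{equation}
\hat h_j=T_jh_j,\qquad \hat m_j=T_jm_j+\tfrac1j .
\end{equation}

\begin{lem}\label{comp}
There are functions $v_j\in C^\infty(\Ss)$ such that
\begin{equation}
v_j\ge\hat h_j,\qquad 0\le Lv_j\le\hat m_j .
\end{equation}
\end{lem}

\begin{proof}
Let $\eta$ be a smooth function on $\R$ with $0\le\eta\le1$, $\eta(0)=0$, and $\eta=1$ on $[1,\infty)$. Consider the equation
\begin{equation}\label{semi}
Lv=\hat m_j\,\eta\big(j(v-\hat h_j)\big).
\end{equation}
Since $L\hat h_j\ge0$, the function $\hat h_j$ is a subsolution. Let $W_j$ be the component function of $\Om_j$ and $\hat W_j=T_jW_j+\frac1j$. Then $\hat W_j\ge\hat h_j+\frac1j$, and $L\hat W_j\le\hat m_j$ by Theorem~\ref{super}. So $\hat W_j$ is a supersolution lying above $\hat h_j$. Monotone iteration with the operator $\Lambda-\Delta$, $\Lambda$ large, yields a smooth solution of \eqref{semi} between the two.
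\end{proof}

From now on, up to the end of Section~\ref{S5}, the origin is the centre of the circumscribed ball, so that $0\le h\le R$. We regard a function $\phi$ on $[-1,1]$ as a function of the first coordinate $t=\xi^1$ on $\Ss$.

\begin{lem}\label{abd}
There are numbers $a,b,\delta\ge0$ with $a+b=I$ and $a\ge\int h$ such that
\begin{equation}\label{split}
A\le a^2-\delta+Rb,
\end{equation}
and such that every continuous $\phi\ge0$ on $[-1,1]$ satisfies
\begin{equation}\label{test}
R\int t\phi\le a\int\phi+\|\phi\|_*\sqrt\delta .
\end{equation}
\end{lem}

\begin{proof}
Put $a_j=\int v_j=\int Lv_j$, $b_j=\int(\hat m_j-Lv_j)$, and $\delta_j=\delta(v_j)$. These numbers are non-negative and $a_j+b_j\to I$. By Lemma~\ref{comp} and \eqref{spec},
\begin{equation}
\begin{aligned}
\int\hat h_j\hat m_j&=\int\hat h_jLv_j+\int\hat h_j(\hat m_j-Lv_j)\\
&\le\int v_jLv_j+b_j\max\hat h_j=a_j^2-\delta_j+b_j\max\hat h_j .
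\end{aligned}
\end{equation}
The left-hand side converges to $\int h\,dm$, so $\delta_j$ is bounded. Let $(a,b,\delta)$ be a subsequential limit of $(a_j,b_j,\delta_j)$. Then \eqref{split} follows from \eqref{mink}, and $a\ge\int h$ follows from $v_j\ge\hat h_j$.

The centre of the circumscribed ball lies in the convex hull of the contact points. Thus there are unit vectors $e_i$ with $Re_i\in\bar\Om$, and weights $\lambda_i>0$, such that $\sum\lambda_i=1$ and $\sum\lambda_ie_i=0$. Define
\begin{equation}
\Phi(\xi)=\sum\lambda_i\,\phi(\spd{e_i}\xi)\ge0 .
\end{equation}
The component of degree one of $\Phi$ is a multiple of $\sum\lambda_i\spd{e_i}\xi$ and therefore vanishes. Furthermore, $\int\Phi=\int\phi$, and $\|\Phi\|_*\le\|\phi\|_*$ by the triangle inequality. Since $h(\xi)\ge R\spd{e_i}\xi$ for each $i$, we deduce from \eqref{CS} that
\begin{equation}
R\int t\phi\le\int\Phi h\le\int\Phi v_j+o(1)\le a_j\int\phi+\|\phi\|_*\sqrt{\delta_j}+o(1).
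\end{equation}
This proves \eqref{test}.
\end{proof}

\begin{lem}\label{rigid}
If $A=I^2$ and $b=\delta=0$, then $\Om$ is a ball.
\end{lem}

\begin{proof}
Choosing $\phi$ in \eqref{test} with support close to $t=1$, we get $R\le a=I$. By \eqref{mink},
\begin{equation}
I^2=A\le\int_M|E_{n-1}|\,|x|\,d\mu\le RI\le I^2 .
\end{equation}
Hence the open set $\{E_{n-1}\ne0\}\subset M$ is contained in the sphere $\{|x|=R\}$. On this set we must then have $|E_{n-1}|=R^{1-n}$, so it is also closed. It meets every component of $M$, and therefore $M$ is that sphere.
\end{proof}

\section{The circumradius estimate and the proof in low dimensions}\label{S5}

Inequality \eqref{split} can be written as
\begin{equation}\label{deficit}
I^2-A\ge2ab+b^2+\delta-Rb .
\end{equation}
The right-hand side is non-negative if $R\le2a$, which is the situation in $\R^3$. But it is enough to know that $R\le2a+2\sqrt\delta$.

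\begin{lem}\label{radius}
If $2\le n\le7$, there is a constant $\theta=\theta(n)<1$ such that
\begin{equation}
R\le2\theta\,(a+\sqrt\delta).
\end{equation}
\end{lem}

\begin{proof}
We apply \eqref{test} to
\begin{equation}
\phi=2t^+(1+10t)=(|t|+10t^2)+(t+10t|t|).
\end{equation}
It suffices to show that both $\int\phi$ and $\|\phi\|_*$ are smaller than $2\int t\phi$.

Let $c=c_n=\int|t|$. The other moments we need are
\begin{equation}
\int t^2=\frac1{n+1},\qquad\int|t|^3=\frac{2c}{n+2},\qquad\int t^4=\frac3{(n+1)(n+3)} .
\end{equation}
Hence
\begin{equation}\label{ab}
\int\phi=c+\frac{10}{n+1},\qquad 2\int t\phi=\frac2{n+1}+\frac{40c}{n+2}.
\end{equation}
The zonal harmonic of degree two is $q=t^2-\frac1{n+1}$, and the component of degree two of $|t|$ is $\gamma q$, where
\begin{equation}
\|q\|^2=\frac{2n}{(n+1)^2(n+3)},\qquad\gamma=\frac{c(n+1)(n+3)}{2(n+2)} .
\end{equation}
Thus $\phi_2=(10+\gamma)q$. Treating the even and the odd part of $\phi$ separately, we find that the squared norm of the components of degree at least three is
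\begin{equation}
\begin{aligned}
r={}&\frac1{n+1}-c^2-\gamma^2\|q\|^2\\
&+100\Big(\frac3{(n+1)(n+3)}-\frac{4(n+1)c^2}{(n+2)^2}\Big).
\end{aligned}
\end{equation}
The weights in the definition of $\|\cdot\|_*$ decrease with $l$, and consequently
\begin{equation}\label{norm}
\|\phi\|_*^2\le\frac n{n+2}(10+\gamma)^2\|q\|^2+\frac n{2(n+3)}\,r .
\end{equation}
Inserting the values of $c_n$ into \eqref{ab} and \eqref{norm} gives the following bounds.
\begin{equation*}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccc}
n&2&3&4&5&6&7\\ \hline
c_n&\frac12&\frac4{3\pi}&\frac38&\frac{16}{15\pi}&\frac5{16}&\frac{32}{35\pi}\\
\int\phi\le&3.834&2.925&2.375&2.007&1.742&1.542\\
\|\phi\|_*\le&2.37&2.20&2.00&1.82&1.66&1.53\\
2\int t\phi\ge&5.666&3.895&2.900&2.273&1.848&1.543
\end{array}
\end{equation*}
In each column the last entry is larger than the two above it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
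Let $\Om$ be connected. From \eqref{deficit}, Lemma~\ref{radius}, and $2b\sqrt\delta\le b^2+\delta$ we obtain
\begin{equation}
I^2-A\ge(1-\theta)(2ab+b^2+\delta)\ge0 .
\end{equation}
If $A=I^2$, then $b=\delta=0$, and $\Om$ is a ball by Lemma~\ref{rigid}. Conversely, balls give equality.

If $\Om$ has several components, with corresponding quantities $A_i$ and $I_i>0$, then $A=\sum A_i\le\sum I_i^2<I^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}\,\textup{(i)}]
By assumption $R\le2\int h\le2a$, so \eqref{deficit} implies $I^2-A\ge b^2+\delta$. The equality case again follows from Lemma~\ref{rigid}.
\end{proof}

\begin{rem}
This argument cannot work in all dimensions. The support function $v=R|t|$ of a segment has mean value $c_nR$ and deficit $\delta(v)=c_n^2R^2$. So the estimate $R\le2a+2\sqrt\delta$ fails for it as soon as $4c_n<1$, that is, for $n\ge10$. This is a limitation of the method and not a counterexample to \eqref{main}.
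\end{rem}

\section{Domains with at most one handle}\label{S6}

In this section $\Om$ is connected and strictly $(n-1)$-convex, and it contains the origin. Then $h\ge0$, at least $n-1$ principal curvatures are positive at each point, and $m$ is the image of $E_{n-1}\,d\mu$ under $\nu$. The \emph{signed support function}
\begin{equation}
U(\xi)=\sum_{\nu(x)=\xi}\sgn E_n(x)\,\spd x\xi
\end{equation}
is defined almost everywhere, and it is integrable by the area formula.

\begin{lem}\label{LU}
We have $LU=m$ in the sense of distributions.
\end{lem}

\begin{proof}
Let $S=d\nu$ and let $C$ be its cofactor tensor. By the Codazzi equations $C$ is divergence free, and $CS=E_n\,\mathrm{id}$, $\tr C=nE_{n-1}$. Given $\f\in C^\infty(\Ss)$, put $u=\spd x\nu$ and $X=(\mathrm{grad}\,\f)\circ\nu$, which is a tangent vector field on $M$. Then
\begin{equation}
\begin{aligned}
\nabla u&=Sx^\top,&\qquad\nabla x^\top&=\mathrm{id}-uS,\\
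\nabla(\f\circ\nu)&=SX,&\qquad\nabla X&=(\mathrm{Hess}\,\f)\,S .
\end{aligned}
\end{equation}
It follows that
\begin{equation}
\dive\big(C(\f(\nu)x^\top-uX)\big)=n\f(\nu)E_{n-1}-nuE_n\,(L\f)(\nu).
\end{equation}
Integrating over $M$ and using the area formula, we obtain $\int\f\,dm=\int UL\f$.
\end{proof}

\begin{lem}\label{pos}
If $\Om$ is algebraic and $\chi(\Om)\ge0$, then $U\ge0$ almost everywhere.
\end{lem}

\begin{proof}
Let $\xi$ be regular. Every point with $\nu=\xi$ is a peak or a pass. The number of peaks minus the number of passes is the degree of $\nu$, which equals $\chi(\Om)$ by Hopf's theorem. Hence a maximizing spanning tree in \eqref{tree} omits exactly $1-\chi(\Om)\le1$ passes. If it omits none, then $U(\xi)=W(\xi)\ge h(\xi)\ge0$. If it omits the pass $x$, then
\begin{equation*}
U(\xi)=W(\xi)-\spd x\xi\ge W(\xi)-h(\xi)\ge0 .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}\,\textup{(ii)}]
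For large $j$ the domains $\Om_j$ satisfy the assumptions of Lemma~\ref{pos}. Let $W_j$ and $U_j$ be their component functions and signed support functions, and put $\hat U_j=T_jU_j$. Then $\hat U_j\ge0$ and $L\hat U_j=T_jm_j\ge0$. Using $h_j\le W_j$, Theorem~\ref{super}, and \eqref{spec}, we deduce
\begin{equation}\label{dual}
\begin{aligned}
\int T_jh_j\,T_jm_j&\le\int T_jW_j\,L\hat U_j=\int\hat U_j\,L(T_jW_j)\\
&\le\int\hat U_j\,L\hat U_j=m_j(\Ss)^2-\delta(\hat U_j).
\end{aligned}
\end{equation}
In the limit, \eqref{mink} and \eqref{approx} yield $A\le\int h\,dm\le I^2$.

Suppose that $A=I^2$. Then $\delta(\hat U_j)\to0$ by \eqref{dual}. Hence all components of positive degree of $m=\lim L\hat U_j$ vanish, i.e., $m=I\,d\xi$. Moreover, equality holds in \eqref{mink}. Since $E_{n-1}>0$, this means that $\spd x\nu=h(\nu)$ on all of $M$, and therefore $U=\chi(\Om)h$ almost everywhere. Lemma~\ref{LU} now gives $\chi(\Om)Lh=I>0$. Thus $h$ is the sum of a constant and a linear function, and the convex hull of $\Om$ is a ball. Every point of $M$ lies on a supporting hyperplane of this ball, so $M$ is its boundary.
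\end{proof}

\end{document}
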